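\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sln}{\mathfrak{sl}_n}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\GL}{\op{GL}}
\newcommand{\SL}{\op{SL}}
\newcommand{\Gal}{\op{Gal}}
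\newcommand{\Sel}{\op{Sel}}
\newcommand{\len}{\op{len}}
\numberwithin{equation}{section}

\begin{document}

\title[Galois representations over finite rings]{Lifting Galois representations with coefficients in a finite ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field, $p$ a prime and $A$ a finite local ring of residue characteristic $p$. We prove that every continuous representation $\Gal(\bar F/F)\to\GL_n(A)$ lifts to a finitely ramified representation over a reduced finite flat $\Z_p$-algebra. No condition is placed on $F$, $p$, $n$ or the residual representation. More generally, we prove a local-global principle for lifts subject to local conditions of sufficiently large dimension. For $n=2$ and $F$ totally real, it yields geometric lifts of prescribed $p$-adic Hodge type.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with absolute Galois group $G_F$, let $p$ be a prime, and let $n\geq2$. Representations of $G_F$ over finite rings arise from congruences between automorphic forms and from torsion in the cohomology of arithmetic groups. They are also the points of Mazur's deformation functors. It is natural to ask which of them come from characteristic zero.

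For representations over a finite field, this problem has a long history. R.~Ramakrishna \cite{Ram} lifted two-dimensional representations by allowing ramification at auxiliary primes. His method was extended by C.~Khare, M.~Larsen and Ramakrishna \cite{KLR}, by S.~Hamblen and Ramakrishna \cite{HR}, and by N.~Fakhruddin, Khare and S.~Patrikis \cite{FKP1,FKP2}, always under hypotheses on the residual image. F.~Scavia \cite{Sca} shows that a lift to the Witt vectors need not exist. Very recently, Y.~Luo \cite{Luo} proved that every representation over a finite field has a finitely ramified lift to the ring of integers $\cO$ of some $p$-adic field. Coefficients in the rings $\cO/\varpi^m$ have been considered by M.~Camporino \cite{Cam}, and by S.~Nikoloski and Patrikis \cite{NP}.

For a general finite ring one cannot hope for a lift to a domain. For instance, a complex conjugation may act on $(\Z/8\Z)^n$ as multiplication by $3$. One has to allow several $p$-adic representations glued along congruences, as in a Hecke algebra. Call a local $\Z_p$-algebra an \emph{order} if it is reduced, finite and flat.

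\begin{question}\label{question}
Let $A$ be a finite local ring of residue characteristic $p$, and let $r:G_F\to\GL_n(A)$ be continuous. Is $r$ the reduction of a finitely ramified representation over an order? If so, can local conditions be imposed on the lift?
\end{question}

\subsection{Statement of the main results}
We answer the first part in full. A \emph{point} of a profinite ring is a continuous homomorphism to the ring of integers of a finite extension of $\Q_p$. A representation over an order has \emph{large image} if, at every point, its image contains the kernel of $\SL_n(\Z_p)\to\SL_n(\F_p)$.

\begin{theorem*}[Theorem \ref{thm all}]
For all $F$, $p$, $A$ and $r$, there are an order $B$, a surjection $B\to A$, and a finitely ramified lift $\rho:G_F\to\GL_n(B)$ of $r$ with large image.
\end{theorem*}

We turn to the second part. Let $\bar r$ be the residual representation, and let $G_v$ be a decomposition group at a place $v$. Given an order $B_0$ and a character $\delta:G_F\to B_0^\times$ lifting $\det\bar r$, let $R_v^\delta$ be the $B_0$-algebra classifying lifts of $\bar r|_{G_v}$ with determinant $\delta$. A \emph{local condition} is a reduced closed subscheme $X_v$ of $\op{Spec}R_v^\delta[1/p]$ whose set of points is stable under conjugation by residually trivial matrices. Write $d_v$ for the least dimension of an irreducible component of $X_v$.

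\begin{ass}\label{ass}
We are given an order $B_0$ with the same residue field as $A$, a homomorphism $B_0\to A$, a lift $\delta:G_F\to B_0^\times$ of $\det r$, and a finite set $S$ containing the places above $p\infty$ and those where $r$ or $\delta$ ramifies. For each $v\in S$ we are given a local condition $X_v$, and a lift $\rho_v:G_v\to\GL_n(B_0)$ of $r|_{G_v}$ with determinant $\delta$, all of whose points lie in $X_v$. Finally,
\begin{equation}\label{numerology}
\sum_{v\in S}\bigl(d_v-(n^2-1)\bigr)\geq0.
\end{equation}
\end{ass}

The inequality says that the expected dimension of the global deformation space is not negative.

\begin{theorem*}[Theorem \ref{main thm}]
Under Assumption \ref{ass}, there are an order $B$ over $B_0$, a surjection of $B_0$-algebras $B\to A$, and a finitely ramified lift $\rho:G_F\to\GL_n(B)$ of $r$ with large image, such that every point of $\rho|_{G_v}$ lies in $X_v$ for all $v\in S$.
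\end{theorem*}

For totally odd two-dimensional representations, equality holds in \eqref{numerology} for potentially semistable conditions of regular weight. This gives geometric lifts, including when $p=2$ or $\bar r$ is reducible (Corollary \ref{cor geometric}). We make no claim about the size of $B$ or the number of auxiliary primes.

\subsection{Method of proof}
The outline is that of Luo's proof for a finite field \cite{Luo}. One first gives the representation a large image modulo a power of $t=\zeta-1$, where $\zeta$ is a root of unity of large $p$-power order. One then lifts step by step, changing the last few digits at each step, and finally makes the ramification finite. This uses Shafarevich's shrinking process \cite[\S9.6]{NSW}, the doubling method of \cite{KLR}, and the relative deformation theory of \cite{FKP1}. We indicate the corresponding statements of \cite{Luo} as we go, and prove them in the generality that we need.

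A new difficulty appears for a ring $C$ which is not a quotient of a discrete valuation ring. Each derivation $D$ of $C$ gives a cocycle $g\mapsto D(g)g^{-1}$ on the image of the representation. When $\mu_p\subset F$, and so always when $p=2$, these are classes in the dual of the adjoint representation which the auxiliary primes do not detect. They are not killed by a bounded power of $t$. We dispose of them by adjoining $p$-power roots to the coefficient ring at each step (Proposition \ref{prop vanishing}). The image must then be enlarged to match the new ring, and for this reason the induction runs over all finite coefficient rings at once (Proposition \ref{prop middle}). After finitely many steps the cyclotomic character kills the classes in question, and the ring stops growing. This last stage requires auxiliary primes for modules which are not killed by $p$.

Three further observations make the argument possible. Nakayama's lemma reduces the theorem to the case $pA=0$. A blow-up then embeds $A$ in the special fibre of an order over which the local lifts are constant to high precision. Finally, the scheme of involutions in $\GL_n$ is flat over $\Z$, which supplies local lifts at the real places when $p=2$.

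\subsection{Organization}
Section \ref{s2} concerns orders and local lifts. In section \ref{s3} we describe the obstruction to lifting and remove most of it with auxiliary primes. Section \ref{s4} contains the group theory needed for the rest of it. In section \ref{s5} we construct a possibly infinitely ramified lift, and in section \ref{s6} we deduce the main results.

\section{Preliminaries}\label{s2}

Let $k$ be the residue field of $A$. A \emph{coefficient ring} is a complete Noetherian local $W(k)$-algebra with residue field $k$. From now on, orders are coefficient rings. For an ideal $\jj$ of a coefficient ring $C$, we write $\SL_n(C,\jj)$ for the kernel of $\SL_n(C)\to\SL_n(C/\jj)$, and $\sln(\jj)$ for the matrices of trace zero with entries in $\jj$. The matrix units are $E_{ij}$, and $x_{ij}(c)=1+cE_{ij}$. The group $\sln(\jj)$ is generated by its \emph{root elements} $c\,gE_{12}g^{-1}$, where $c\in\jj$ and $g\in\GL_n(C)$. We write $\chi$ for the $p$-adic cyclotomic character, $q_v$ for the norm of a finite place, and $M^*$ for the Cartier dual of a finite module $M$. The Galois group of the maximal extension of $F$ unramified outside $T$ is $G_{F,T}$.

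\subsection{Local lifts}

\begin{lemma}\label{lemma points}
Let $R$ be a profinite local $W(k)$-algebra with residue field $k$, and let $\mathcal X$ be a set of points of $R$ whose kernels have intersection zero. Every continuous homomorphism from $R$ to a finite ring factors through an order $R/\bigcap_{i=1}^m\ker x_i$, with $x_i\in\mathcal X$.
\end{lemma}

\begin{proof}
The kernels are closed and $R$ is compact. Hence any open ideal contains a finite intersection of them.
\end{proof}

If $R$ is a reduced $p$-torsion free coefficient ring, the lemma applies to any Zariski dense set of closed points of $\op{Spec}R[1/p]$. Let $R_v^\square$ be the universal lifting ring of $\bar r|_{G_v}$ over $W(k)$. For finite $v$, put $n_v=[F_v:\Q_p]$ if $v\mid p$, and $n_v=0$ otherwise.

\begin{lemma}\label{lemma finite places}
Let $v$ be finite, $B_0$ an order, and $\delta$ a lift of $\det\bar r$ to $B_0$. Then $R_v^\delta$ is reduced, and flat over $B_0$ of pure relative dimension $(n^2-1)(1+n_v)$.
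\end{lemma}

\begin{proof}
The ring $R_v^\square$ is reduced, and flat over $W(k)$ of relative dimension $n^2(1+n_v)$. This is proved in \cite{BIP} for $v\mid p$, and is \cite[Theorem 2.5]{Sho} for $v\nmid p$. In characteristic $p$, the lifts of the trivial character form a space of dimension $1+n_v$. Twisting gives a finite map from its product with $\op{Spf}(R_v^\delta\otimes_{B_0}k)$ to $\op{Spf}(R_v^\square/p)$. Hence $\dim R_v^\delta\otimes_{B_0}k\leq(n^2-1)(1+n_v)$.

On the other hand, $R_v^\delta$ has a presentation over $B_0$ with $\dim Z^1(G_v,\sln(k))$ variables and $\dim H^2(G_v,\sln(k))$ relations. The difference is $(n^2-1)(1+n_v)$ by the local Euler characteristic formula. So the relations form a regular sequence in the special fibre, which gives flatness and the dimension. In characteristic zero, a lift is uniquely a twist of a lift with fixed determinant. Thus, up to a finite extension of scalars, a power series ring over a completed local ring of $R_v^\delta[1/p]$ is a completed local ring of $R_v^\square[1/p]$. It follows that $R_v^\delta$ is reduced.
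\end{proof}

\begin{lemma}\label{lemma real}
If $v$ is real, then $R_v^\square$ is reduced and $p$-torsion free.
\end{lemma}

\begin{proof}
Let $X$ be a generic $n\times n$ matrix. The scheme of involutions $1+X$ has coordinate ring $P=\Z[X]/(X^2+2X)$, and is smooth over $\Q$. It suffices to show that $P$ is torsion free. For the degree filtration, $\op{gr}P$ is a quotient of $\bar P=\Z[X]/(X^2)$.

Write $\det(1+aX)=\sum_jc_ja^j$. For $2i\leq n$, let $T_i$ be the quotient of $\bar P$ by $c_1,\dots,c_n$ and the minors of size $i+1$. By a theorem of Strickland \cite{Str}, $T_i\otimes\kappa$ is reduced for every field $\kappa$. A square-zero matrix over $\bar\F_p$ lifts to one of the same rank in characteristic zero. Hence the torsion of $T_i$ lies in $pT_i$ for every $p$, and so it vanishes.

Over $\bar P$ we have $(1+aX)(1+bX)=1+(a+b)X$, so $c_ic_j$ is a multiple of $c_{i+j}$. By Jacobi's identity, the entries of $\det(1+aX)\bigwedge^l(1-aX)$ are, up to sign, minors of $1+aX$ of size $n-l$. If $j+2l>n$, the coefficient of $a^{j+l}$ is therefore zero, and so $c_j\bigwedge^lX$ has entries in $(c_{j+1},\dots,c_n)$. Filtering $\bar P$ by the ideals $(c_j,\dots,c_n)$, we obtain equivariant surjections
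\[\bigoplus_{j=0}^nT_{\lfloor(n-j)/2\rfloor}\longrightarrow\op{gr}\bar P,\qquad\bar P\longrightarrow\op{gr}P.\]
The variety $\op{Spec}(T_i\otimes\mathbb C)$ is normal \cite{KP}, and is resolved by the cotangent bundle of a Grassmannian. So $T_i\otimes\mathbb C$ is isomorphic as a $\GL_n$-module to $\mathbb C[\GL_n/(\GL_i\times\GL_{n-i})]$. The multisets $\{\lfloor(n-j)/2\rfloor\}$ and $\{\min(j,n-j)\}$, for $0\leq j\leq n$, agree. Hence the direct sum above and $P$ have the same finite multiplicities over $\mathbb C$, and both surjections are bijective over $\mathbb C$. Since the direct sum is torsion free, so are $\bar P$ and $P$.
\end{proof}

\subsection{A tower of orders}\label{s setting}
From here until the end of \S\ref{s finite}, we suppose that Assumption \ref{ass} holds and, in addition, that
\begin{equation}\label{setting}
pA=0,\quad B_0\to A\text{ is onto},\quad\text{every point of }\rho_v\text{ is a smooth point of }X_v.
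\end{equation}
Let $I=\ker(B_0\to A)$, and choose $h\geq1$ with $I^h\subset pB_0$. Put
\[\beta=80p,\qquad N=7(\beta+1).\]
Choose $s$ such that $e=(p-1)p^{s-1}>Nh$. Let $\zeta$ be a primitive $p^s$-th root of unity, and put $\Lambda=W(k)[\zeta]$ and $t=\zeta-1$. Thus $p\Lambda=t^e\Lambda$.

\begin{lemma}\label{lemma tower}
There are orders $B_N\subset B_{N+1}\subset\cdots$ over $B_0\otimes_{W(k)}\Lambda$ such that, for every $m\geq N$,
\begin{enumerate}
\item $I\subset t^NB_m$, and the induced map $A\to B_m/t$ is injective;
\item every element of $B_m$ is a $p^2$-th power in $B_{m+1}/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B'=B_0\otimes\Lambda$. In $B'[1/p]$ we have $(t^{-N}I)^h\subset tB'$. Hence $B_N=\sum_{0\leq j<h}t^{-Nj}I^jB'$ is an order. If $b\in B_0\cap tB_N$, then $t^{Nh}b\in t^{Nh+1}B'+IB'$. Since $B'/IB'=A[t]/(t^e)$ and $e>Nh$, this forces $b\in I$.

Given $B_m$, choose $W(k)$-algebra generators $u_i\equiv1$ modulo the maximal ideal, and let $B_{m+1}=B_m[w_i]/(w_i^{p^2}-u_i)$. This ring is local, free over $B_m$, and \'etale over $B_m$ after inverting $p$. So it is an order, and both assertions hold.
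\end{proof}

Fix a finite Galois extension $L/F$ containing $\mu_{2p^s}$, unramified outside $S$, such that $r=1$ and $\delta\equiv1\bmod np^2$ on $G_L$. Using the logarithm, define on $G_L$ the homomorphisms
\[\delta^{1/n}\quad\text{and}\quad\Sigma=\op{diag}\bigl(\chi^{(n-1)/2},\chi^{(n-3)/2},\dots,\chi^{(1-n)/2}\bigr).\]
Both are trivial modulo $p$. For a representation $\rho$ of $G_F$ over a $B_0$-algebra, we put $\rho^\circ=\rho|_{G_L}\otimes\delta^{-1/n}$.

\section{Deformation theory}\label{s3}

\subsection{The obstruction}
Let $C$ be a finite local ring of residue characteristic $p$, let $\ii$ be an ideal of square zero, and put $M=\sln(\ii)$. A \emph{lifting problem} consists of a representation $\rho:G_F\to\GL_n(C/\ii)$, a lift of $\det\rho$ to $C$, and lifts $\tilde\rho_v$ of $\rho|_{G_v}$ with that determinant for all $v$, almost all unramified. Global lifts are required to have that determinant too.

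Choose a continuous set-theoretic lift $\varsigma$ of $\rho$ with the given determinant. Write
\[\varsigma(g)\varsigma(g')=(1+\omega(g,g'))\varsigma(gg'),\qquad\varsigma|_{G_v}=(1+b_v)\tilde\rho_v,\]
so that $db_v=\omega$ on $G_v$. Let $\phi\in Z^1(G_F,M^*)$. Since $H^3(G_F,\bar F^\times)=0$, we may write $\omega\cup\phi=d\eta$. Put
\[o(\phi)=\sum_v\op{inv}_v(b_v\cup\phi-\eta).\]
Almost all terms vanish. By the reciprocity law for the Brauer group, this defines a homomorphism $o:H^1(G_F,M^*)\to\Q/\Z$, independent of the choices. Two properties are immediate from the formula. Twisting $\tilde\rho_v$ by a cocycle $z$ subtracts the local pairing $\langle z,\cdot\rangle_v$ from $o$. Pushing the problem forward along a map $(C,\ii)\to(C',\ii')$ composes $o$ with the dual of $M\to M'$.

\begin{lemma}\label{lemma PT}
Let $T$ be a finite set containing the places above $p\infty$ and those where $M$ ramifies. Suppose that $o$ vanishes on $H^1(G_{F,T},M^*)$. Then $\rho$ has a lift which is $(1+M)$-conjugate to $\tilde\rho_v$ at every $v\in T$, and differs from $\tilde\rho_v$ by an unramified class at every $v\notin T$.
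\end{lemma}

\begin{proof}
The image of the compact group $\prod_{v\notin T}H^1_{\rm ur}(G_v,M)$ in the dual of $H^1(G_F,M^*)$ is the annihilator of $H^1(G_{F,T},M^*)$. After twisting by unramified classes outside $T$, we may thus assume that $o=0$. For everywhere locally trivial $\phi$, the value $o(\phi)$ is the Poitou--Tate pairing of $\omega$ with $\phi$ \cite[I.4]{Mil}. So $\omega$ is a coboundary and a global lift exists. Its differences from the $\tilde\rho_v$ are orthogonal to $H^1(G_F,M^*)$. By \cite[Theorem I.4.10]{Mil} they come from a global class, and we twist by it.
\end{proof}

The next observation is \cite[Lemma 2.2]{Luo}.

\begin{lemma}\label{lemma window}
Let $\pi$ be a non-zero-divisor in the maximal ideal of a finite flat local $\Z_p$-algebra, and let $m\geq2a$. Consider a lifting problem from level $\pi^m$ to level $\pi^{m+a}$. The obstruction of the induced problem from level $\pi^{m-a+1}$ to level $\pi^{m+1}$ vanishes on every class killed by $\pi^{a-1}$.
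\end{lemma}

\begin{proof}
Both modules are $\sln$ modulo $\pi^a$, and the map between them is multiplication by $\pi^{a-1}$.
\end{proof}

\subsection{Auxiliary primes}
The following lemma is a variant of the pigeonhole argument in \cite[\S9.5]{NSW} and \cite{KLR}. We write $\op{rec}$ for the reciprocity map.

\begin{lemma}\label{lemma primes}
Let $\ell>1$ be a power of $p$, and $K/F$ a finite Galois extension containing $\mu_{2\ell}$. Let $T$ be a finite set of places of $F$, containing those above $2p\infty$ and those ramified in $K$, such that $\cO_{K,T}$ is principal. Let $\xi\in\prod_{w\mid T}K_w^\times$ be $1$ at all places but at most one, whose restriction to $F$ splits completely in $K$. Let $\gamma\in G_K$ act as $\op{rec}(\xi)^{-1}$ on the maximal abelian extension of $K$ of exponent $2\ell$ unramified outside $T$. Let $K''/K$ be a finite Galois extension unramified outside $T$. Then there is $\alpha\in K^\times$ such that
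\begin{enumerate}
\item $\alpha/\xi$ is an $\ell$-th power at every place above $T$;
\item $\alpha\cO_{K,T}=w_0\cdots w_\ell$, where the $w_i$ lie over distinct places of $F$ which split completely in $K$, and have Frobenius conjugate to $\gamma$ in $K''$;
\item $\alpha$ is an $\ell$-th power at $gw_i$, for all $i$ and all $g\neq1$ in $\Gal(K/F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\pi\in\cO_{K,T}$ \emph{suitable} if it generates a prime as in (2), and $\pi/\xi$ is a $2\ell$-th power above $T$. A \emph{condition} prescribes the $\ell$-th power residue symbols of $\pi$ at finitely many primes outside $T$. Under any condition, infinitely many primes have a suitable generator. Indeed, the local requirements on $\pi$ prescribe a Frobenius element in a finite abelian extension of exponent $2\ell$. The intersection of this extension with $K''$ is unramified outside $T$, so the prescription agrees with $\gamma$ there, and Chebotarev's theorem applies.

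For suitable $\pi,\pi'$, either equal or lying over different places of $F$, put $[\pi,\pi'](g)=(\pi/g\pi')_\ell$ for $g\neq1$. For a function $f$ with values in roots of unity, put $f^*(g)=g(f(g^{-1}))$. At each place above $T$, one of $\pi$ and $g\pi'$ is a $2\ell$-th power. Hence the reciprocity law gives $[\pi',\pi]=[\pi,\pi']^*$, and likewise for $2\ell$-th power symbols.

We claim that $u=[\pi,\pi]$ has the form $ff^*$, with $f$ valued in $\mu_\ell$. On a pair $g\neq g^{-1}$, take $f(g)=u(g)$ and $f(g^{-1})=1$. For an involution $g$, take $f(g)=(\pi/g\pi)_{2\ell}$. This is fixed by $g$ and has square $u(g)$. It lies in $\mu_\ell$ if $(\pi/g\pi)_2=1$. To check this, induce the quadratic character of $\pi$ from $K$ to $K^g$, and consider the second Stiefel--Whitney class in $\op{Br}(K^g)$. At a place which does not split in $K$, the representation is unramified or has a trivial summand, so the class vanishes. At a split place it is the Hilbert symbol of $\pi$ and $g\pi$. This is trivial except below $\pi$, where it is $(\pi/g\pi)_2$. The claim follows from the product formula.

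There are finitely many possible functions $u$. We can find a condition, and one function $u$, such that every extension of the condition is satisfied by suitable generators $\pi$ of infinitely many primes with $[\pi,\pi]=u$. Otherwise we could exclude the values of $u$ one after another, and reach a condition satisfied by only finitely many primes. Write $u=ff^*$. Choose $\pi_0,\dots,\pi_\ell$ in turn, each over a new place of $F$, with
\[[\pi_i,\pi_i]=u,\qquad[\pi_i,\pi_{i+1}]=f^{-1},\qquad[\pi_{i+1},\pi_i]=(f^*)^{-1},\]
and all other brackets trivial. Here indices are taken modulo $\ell+1\geq3$. This is possible because it suffices to prescribe $[\pi_j,\pi_i]$ for $j>i$. Then $\alpha=\prod_i\pi_i$ has the required properties.
\end{proof}

\subsection{Admissible representations}
Let $Z\simeq(\Z/p^s\Z)^d$, written multiplicatively, and let $\psi:G_F\to Z$ be a character which is trivial on $G_v$ for all $v\in S$. Let $C$ be a coefficient ring over $B_0[Z]$. We also regard $\psi$ as valued in $C^\times$.

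\begin{definition}
A representation of $G_v$ over $C$ with determinant $\delta\psi$ is \emph{admissible} if one of the following holds.
\begin{enumerate}
\item $v\in S$, and it is conjugate to $\rho_v$ by a residually trivial matrix.
\item $v\notin S$, and it is unramified.
\item $v\notin S$ splits completely in $L$, and it is conjugate to $\delta^{1/n}\otimes(\psi\oplus1^{n-1})$.
\item $v\notin S$ splits completely in $L$, $\psi|_{G_v}=1$, and it is conjugate to the twist by $\delta^{1/n}$ of a tame representation $\sigma\mapsto\Sigma(\sigma)$, $\tau\mapsto x_{12}(c)$. Here $c\in\m_C$, $\sigma$ is a Frobenius lift and $\tau$ generates tame inertia.
\end{enumerate}
In the last case we call it \emph{Steinberg of depth} $v_p(q_v-1)$. A representation of $G_F$ is \emph{admissible} if all of its local restrictions are.
\end{definition}

Admissibility is preserved by change of $(C,Z)$. An admissible local representation has an admissible lift along any surjection of coefficient rings over $B_0[Z]$.

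The next result extends \cite[Lemmas 5.1 and 5.2]{Luo}. Let $C$ be finite, let $\ii\subset\jj$ be proper ideals with $\ii^2=0$, and let $\ell>1$ be a power of $p$ killing $\ii$. Let $\rho$ be admissible over $C/\ii$, and put $M=\sln(\ii)$. Let $K/F$ be a finite Galois extension containing $L(\mu_{2\ell})$, such that $G_K$ acts trivially on $M$ and $\Sigma(G_K)\equiv1\bmod\jj$. Let $K'$ be the extension of $K$ cut out by $\psi$ and $\rho^\circ\bmod\jj$. Let $\mathcal E\subset\GL_n(C)$ be the group of matrices which lift $\rho^\circ(\gamma)$ and have determinant $\psi(\gamma)$, for some $\gamma\in G_K$.

\begin{proposition}\label{prop auxiliary}
Let $\tilde\rho_v$ be admissible local lifts, unramified outside a finite set $T$ which contains $S$ and the places ramified in $K'$. Suppose that
\[[\mathcal E,\mathcal E]\supset\SL_n(C,\jj)\qquad\text{and}\qquad o=0\text{ on }H^1(K'/F,M^*).\]
Then $\rho$ has an admissible lift to $C$ which is $(1+M)$-conjugate to $\tilde\rho_v$ at every $v\in T$. At its ramified places outside $T$ it is Steinberg, of depth bounded in terms of $K'$ and $\ell$.
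\end{proposition}

\begin{proof}
Fix $\gamma_*\in G_{K'}$ with $\chi(\gamma_*)\neq1$, and put $\nu=v_p(\chi(\gamma_*)^{2\ell}-1)$. Let $\rho'$ be $\rho$ or a lift of it. Given $\gamma_0\in G_{K'}$ and $g\in\GL_n(C)$, there is $\gamma\in G_{K'}$ with the same image as $\gamma_0$ in $G_K^{\rm ab}/2\ell$, such that
\begin{equation}\label{adjust}
\rho'^\circ(\gamma)=g\Sigma(\gamma)g^{-1},\qquad v_p(\chi(\gamma)-1)\leq\nu.
\end{equation}
Indeed, $\gamma_0$ or $\gamma_0\gamma_*^{2\ell}$ satisfies the inequality. Both sides of the equation lie in $\SL_n(C,\jj)$. Since $1+M$ is central in $\mathcal E$, we can make them equal by multiplying by an element of $[G_K,G_K]$.

\emph{Step 1.} Consider the characters $\phi\mapsto\langle Y,\phi(\gamma)\rangle$ of the finite group $H^1(G_{F,T},M^*)$, where $Y\in M$ is a root element and $\gamma\in G_{K'}$. Their common kernel is $H^1(K'/F,M^*)$. So, identifying $\mu_\ell$ with $\frac1\ell\Z/\Z$, we can write
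\[o(\phi)=\sum_i\langle Y_i,\phi(\gamma_i)\rangle,\qquad Y_i=c_ig_iE_{12}g_i^{-1}.\]
We may assume that $(\gamma_i,g_i)$ satisfies \eqref{adjust} for $\rho$. Choose distinct odd places $v_i\notin T$ with Frobenius $\sigma_i$ equal to $\gamma_i$ in a sufficiently large finite extension. Replace $\tilde\rho_{v_i}$ by the Steinberg lift given by $\sigma_i\mapsto g_i\Sigma(\sigma_i)g_i^{-1}$ and $\tau_i\mapsto1+Y_i$. For the appropriate generator $\tau_i$, this subtracts the $i$-th term from $o$. By Lemma \ref{lemma PT}, there is a lift $\rho'$ with all the required properties, except that at each $v_i$ it is a twist of the chosen lift by an unramified class.

\emph{Step 2.} We remove these unramified classes, one root element at a time. Let $v$ be one of the $v_i$, and let $Y=cgE_{12}g^{-1}\in M$. Let $T'$ be a set as in Lemma \ref{lemma primes} which contains $T$, the $v_i$, and all places where $\rho'$ ramifies. It is enough to find a class $f\in H^1(G_F,M)$ with the following properties. It is trivial on $T'\setminus\{v\}$, it is unramified at $v$ with value $Y$ on Frobenius, and $(1+f)\rho'$ is Steinberg of depth at most $\nu$ at its ramified places outside $T'$.

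Let $w\mid v$ be the place of $K$ belonging to $G_v$. For an element $\alpha$, write $\kappa_\alpha$ for its Kummer character, with values in $\Z/\ell\Z$. Take a unit $\xi\in K_w^\times$ such that $\kappa_\xi$ sends Frobenius to $1$. Then $\op{rec}(\xi)^{-1}$ is the image of an inertia element $\gamma_0$, which lies in $G_{K'}$. Choose $\gamma$ as in \eqref{adjust}. Apply Lemma \ref{lemma primes} with $K''$ containing $K'$, the field cut out by $\rho'$ and $\delta^{1/n}$ over $C$, and enough $p$-power roots of unity. Put
\[f=\op{cor}_{K/F}(\kappa_\alpha\otimes Y).\]
The localization of $f$ at a place of $F$ is the sum of the corestrictions from the places above it. Hence $f$ is as required on $T'$, and outside $T'$ it ramifies only below the $w_i$. On the decomposition group of $w_i$ it equals $\kappa_\alpha Y$, by (3). Choosing a Frobenius lift in the kernel of $\kappa_\alpha$, we see from \eqref{adjust} that $(1+f)\rho'$ is Steinberg there.
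\end{proof}

\section{Controlling the image}\label{s4}

Let $z_1,\dots,z_d$ be a basis of $Z$, and let $C$ be a finite coefficient ring over $B_0[Z]$. Write $1+y_i$ for the image of $z_i$, and $\fa=(y_1,\dots,y_d)$. Put
\[H(C)=\{(g,z)\in\GL_n(C)\times Z\mid g\equiv1\bmod\fa,\ \det g=z\}.\]
If $C$ is a $\Lambda$-algebra then, unless we say otherwise, $Z=\langle\zeta\rangle$ and $\fa=tC$. We call a conjugate of $E_{11}$ a \emph{projector}. For the next lemma, compare \cite[Lemma 6.1]{Luo}.

\begin{lemma}\label{lemma commutators}
\begin{enumerate}
\item The commutator subgroup of $H(C)$ is $\SL_n(C,\fa^2)$.
\item Suppose that a subgroup of $H(C)$ contains, for each $i$ and each projector $P$, an element $(g,z_i)$ with $g\equiv1+y_iP\bmod\fa^2$. Then it is all of $H(C)$.
\item Let $C$ be a $\Lambda$-algebra and $a\geq1$. The groups $x_{ij}(t^aC)$ generate a group containing $\SL_n(C,t^{2a})$. If $a\neq e$, the commutator subgroup of $\SL_n(C,t^a)$ contains $\SL_n(C,t^{6a})$.
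\end{enumerate}
\end{lemma}

\begin{proof}
For a proper ideal $\mathfrak b$, the filtration by $\mathfrak b\m_C^j$ shows that $\SL_n(C,\mathfrak b)$ is generated by the $\GL_n(C)$-conjugates of $x_{12}(\mathfrak b)$. The commutator of $1+y_iE_{11}$ and $x_{12}(c)$ is $x_{12}(y_ic)$, and (1) follows. Since $E_{11}+cE_{12}$ is a projector, every root element is a difference of two projectors. So the subgroup in (2) maps onto the abelianization of the $p$-group $H(C)$, which proves (2).

The first assertion of (3) follows from the triangular decomposition and the identity
\begin{equation}\label{sl2}
x_{12}(b)x_{21}(c)=x_{21}(c/z)\op{diag}(z,z^{-1})\,x_{12}(b/z),\qquad z=1+bc.
\end{equation}
For $z=1+t^a$, the commutator of $\op{diag}(z,z^{-1})$ and $x_{12}(c)$ is $x_{12}((z^2-1)c)$. If $a\neq e$, then $z^2-1$ divides $t^{2a}$ in $\Lambda$. So the commutator subgroup contains every $x_{ij}(t^{3a}C)$.
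\end{proof}

Suppose that $IC\subset\fa$. An admissible $\rho$ over $C$ is \emph{full} if $\rho\equiv r\bmod\fa$ and $(\rho^\circ,\psi)(G_L)=H(C)$. By Lemma \ref{lemma commutators}, this depends only on $\psi$ and $\rho\bmod\fa^2$. If moreover $IC=0$, then $(\rho,\psi)$ and restriction to $L$ map $G_F$ onto the group
\[\cG(C)=\{(g,z,\sigma)\in\GL_n(C)\times Z\times\Gal(L/F)\mid g\equiv r(\sigma)\bmod\fa,\ \det g=z\det r(\sigma)\},\]
which does not depend on $\rho$. The following proposition is the reason for adjoining roots in Lemma \ref{lemma tower}.

\begin{proposition}\label{prop vanishing}
Let $C$ be a finite coefficient ring over $A\otimes_{W(k)}\Lambda$, and let $C_0$ be a subalgebra all of whose elements are $p^2$-th powers in $C$. Let $M=\sln(\Z)\otimes V'$ for a finite $C$-module $V'$. Then $t^\beta$ kills the image of
\[H^1(\cG(C),M^*)\longrightarrow H^1(\cG(C_0),M^*).\]
\end{proposition}

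\begin{proof}
As a module over $H(C)$, we have $M^*=\mathfrak t\oplus\bigoplus_{i\neq j}VE_{ij}$. Here $V$ is the dual of $V'$, and $\mathfrak t$ is the quotient of $V^n$ by the diagonal. Note that $pC=0$. Let $\phi$ be a cocycle on $\cG(C)$. We shall repeatedly multiply $\phi$ by a power of $t$ or change it by a coboundary.

Let $D$ be the diagonal subgroup of $H(C)$, and let $\tau_i=(1+tE_{ii},\zeta)\in D$. As $D$ is abelian and $\tau_i$ acts on $VE_{ij}$ by $\zeta$, the group $H^1(D,VE_{ij})$ is killed by $t$. After multiplying by $t$, we may assume that $\phi|_D$ is a homomorphism to $\mathfrak t$. It then vanishes on $D^p$, so that
\begin{equation}\label{equivariant}
\phi(dgd^{-1})=d\,\phi(g)\qquad(d\in D^p).
\end{equation}
Put $u=t^{2p}$. By the hypothesis on $C_0$, every $z\in1+uC_0$ is the $2p$-th power of an element of $1+tC$. So $D^p$ contains $\op{diag}(z,z^{-1},1,\dots,1)$, and an element acting on $E_{12}$ by $z$.

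We analyse $\phi(x_{12}(c))$ for $c\in tC$; the other roots are treated simultaneously. Apply \eqref{equivariant} to $\tau_l^p$ with $l\geq3$. After multiplying by $t^p$, we may write
\[\phi(x_{12}(c))=f_+(c)E_{12}+f_0(c)+f_-(c)E_{21},\qquad f_0(c)\in\mathfrak t.\]
The cocycle relation shows that $f_-$ is additive, that $f_0$ is additive if $f_-=0$, and that $f_+$ is additive on any ideal where $f_-$ and $f_0$ vanish. For $z\in1+uC_0$, equation \eqref{equivariant} gives
\[f_\pm(zc)=z^{\pm1}f_\pm(c),\qquad f_0(zc)=f_0(c).\]
Apply this to the equality $(1+u)+(1+tu)=1+(1+u+tu)$. We find that $f_-$ is killed by $tu^2(2+u+tu)$, which divides $t^{6p+1}$. Multiply by $t^{6p+1}$. Then $f_-=0$, and $f_0$ vanishes on $utC$. On this ideal $f_+$ is additive and commutes with multiplication by $uC_0$. Hence $ut\,f_+(c)=c\,f_+(ut)$ for $c\in u^2tC_0$. After multiplying by $t^{2p+1}$, we therefore have
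\[\phi(x_{ij}(c))=c\,v_{ij}E_{ij}\qquad(c\in t^{4p+1}C_0)\]
for some $v_{ij}\in V$.

Changing $\phi$ by the coboundary of an element of $\mathfrak t$, we arrange that $v_{1j}=0$ for all $j$. Apply $\phi$ to \eqref{sl2} for the indices $1,j$, with $b=c=t^{4p+1}$. The $E_{1j}$-component gives $t^{12p+3}v_{j1}=0$. After multiplying by $t^{12p+3}$, the cocycle vanishes on the group generated by the $x_{1j}(t^{4p+1}C_0)$ and $x_{j1}(t^{4p+1}C_0)$. This group contains every $x_{ij}(t^{8p+2}C_0)$, and hence contains $U=\SL_n(C_0,\epsilon)$, where $\epsilon=t^{16p+4}$.

Since $U$ is normal in $\cG(C_0)$, the values of $\phi$ on $\cG(C_0)$ are fixed by $U$. The diagonal matrices with entries $(1+\epsilon)^{\pm1}$ show that $\epsilon^2(M^*)^U\subset\mathfrak t$. The matrices $x_{ij}(\epsilon)$ then show that $\epsilon^3(M^*)^U=0$. The total exponent of $t$ that we have used is $69p+18\leq\beta$.
\end{proof}

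We also need a form of Shafarevich's shrinking process. For each $R\geq1$, suppose given a finite quotient $\tilde\cG$ of $G_F$ and a finite $\F_p[\tilde\cG]$-module $\tilde M$. For each $\varepsilon\in\{0,1\}^R$, suppose given a compatible pair of homomorphisms
\[\theta_\varepsilon:(\tilde\cG,\tilde M)\longrightarrow(\cG,M),\]
whose target is finite and independent of $R$, with $pM=0$. All groups and maps lie over $\Gal(L/F)$. Call the family \emph{polynomial} if, for some fixed injection of the set $\cG\times M$ into a finite $\F_p$-vector space, all the maps $\varepsilon\mapsto\theta_\varepsilon(g,Y)$ are given by polynomials of degree bounded independently of $R$.

\begin{lemma}\label{lemma shrink}
For a polynomial family, if $R$ is large enough, then for every homomorphism $\tilde o:H^1(\tilde\cG,\tilde M^*)\to\Q/\Z$ there is $\varepsilon\neq0$ such that $\tilde o\circ\theta_\varepsilon^*=\tilde o\circ\theta_0^*$ on $H^1(\cG,M^*)$.
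\end{lemma}

\begin{proof}
Extend $\tilde o$ linearly from cocycles to all cochains. It then has the form $\phi\mapsto\sum_j\langle Y_j,\phi(g_j)\rangle$. Fix a cocycle $\phi$ on $\cG$. The function $(g,Y)\mapsto\langle Y,\phi(g)\rangle$ on $\cG\times M$ is given by a polynomial, as is every function on a finite $\F_p$-vector space. So $\tilde o(\theta_\varepsilon^*\phi)-\tilde o(\theta_0^*\phi)$ is a polynomial in $\varepsilon$ of bounded degree, with no constant term. Let $\phi$ run through a basis, substitute $\varepsilon_l=b_l^{p-1}$, and apply the Chevalley--Warning theorem.
\end{proof}

\section{Lifting to characteristic zero}\label{s5}

We lift in three stages. The first corresponds to \cite[Proposition 6.2]{Luo}.

\begin{proposition}\label{prop start}
For every finite coefficient ring $C$ over $B_N/t^N$, there are a character $\psi$ and a full admissible representation over $C$.
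\end{proposition}

\begin{proof}
Here $IC=0$, so $r$ is a representation over $C$. Put $C_{d,j}=C[y_1,\dots,y_d]/(y)^j$ for $j\leq N$. Since $N\leq p^s$, we may let $Z=(\Z/p^s\Z)^d$ act by $z_i\mapsto1+y_i$. We show by induction on $j\geq2$ that there is a full admissible representation over $C_{d,j}$ for every $d$. The proposition follows on taking $d=1$, $j=N$ and $y_1\mapsto t$.

Let $j=2$. For each index $i$ and each projector $P\in M_n(C)$ in turn, apply Lemma \ref{lemma primes} with $K=L$, $\ell=p^s$, $\xi=1$ and $\gamma=1$, to obtain $\alpha_{i,P}$. Each time, let $T$ contain $S$ and the places already used, and let $K''$ contain the $\ell$-th roots of all conjugates of the earlier elements. Write $\kappa_{i,P}$ for the Kummer character of $\alpha_{i,P}$. Choose cocycles $f_i$ representing $\sum_P\op{cor}_{L/F}(\kappa_{i,P}\otimes P)$, and put
\[\rho=\Bigl(1+\sum_iy_if_i\Bigr)r,\qquad\psi=\prod_{i,P}z_i^{\op{cor}\kappa_{i,P}}.\]
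The classes $f_i$ and the character $\psi$ are trivial on $S$. At a prime dividing $\alpha_{i,P}$ outside the corresponding $T$, all other terms are locally trivial. There $\rho=1+y_i\kappa_{i,P}P$ and $\psi=z_i^{\kappa_{i,P}}$. So $\rho$ is admissible. The inertia groups at these primes show that it is full, by Lemma \ref{lemma commutators}(2).

Now let $2\leq j<N$. Take a full admissible representation over $C_{dR,j}$, with variables $y_{i,l}$ for $l\leq R$, and choose admissible local lifts to $C_{dR,j+1}$. Let $\tilde o$ be the obstruction. Define $\theta_\varepsilon$ by $y_{i,l}\mapsto\varepsilon_ly_i$ and $z_{i,l}\mapsto z_i^{\varepsilon_l}$. This gives a polynomial family with target
\[\cG=\cG(C_{d,j}),\qquad M=\sln\bigl((y)^j/(y)^{j+1}\bigr).\]
To see this for the $Z$-coordinate, embed $Z$ in $\F_p[Z]$, write $z^{\varepsilon_l}=1+\varepsilon_l(z-1)$, and use that the augmentation ideal is nilpotent. The map $\theta_0$ is zero on the module. By Lemma \ref{lemma shrink}, for large $R$ there is $\varepsilon\neq0$ such that the obstruction of the specialized problem vanishes on $H^1(\cG,M^*)$. The specialized representation over $C_{d,j}$ is full. Proposition \ref{prop auxiliary} applies with $K=L$, $\ell=p$ and $\ii=\jj=(y)^j$, by Lemma \ref{lemma commutators}(1). It gives the lift to $C_{d,j+1}$.
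\end{proof}

In the second stage we climb the tower of Lemma \ref{lemma tower}.

\begin{proposition}\label{prop middle}
For every $m\geq N$ and every finite coefficient ring $C$ over $B_m/t^m$, there are a character $\psi$ and a full admissible representation over $C$.
\end{proposition}

\begin{proof}
The case $m=N$ is Proposition \ref{prop start}. Assume the result for $m$, and let $C$ be a finite coefficient ring over $B_{m+1}/t^{m+1}$. Put $a=\beta+1$ and $b=6a$, so that $b<m-\beta$ and $b<N<e$. Choose $D$ with $\m_C^D=0$. For $R\geq1$, let
\[\tilde B=B_m[X_{c,l}\mid c\in\m_C,\ 1\leq l\leq R]/(X)^D,\]
and define $B_m$-algebra maps $\theta_\varepsilon:\tilde B\to C$ by $X_{c,l}\mapsto\varepsilon_lc$. They are surjective for $\varepsilon\neq0$, while $\theta_0$ factors through $B_m$.

By induction, there is a full admissible $\tilde\rho$ over $\tilde B/t^m$. Choose admissible local lifts to $\tilde B/t^{m+a}$, and let $\tilde o$ be the obstruction. Since $\tilde B$ is flat over $\Lambda$, division by $t^m$ identifies the module of this problem with $\tilde M=\sln(\tilde B/t^a)$. Push the problem forward along $\theta_\varepsilon$ to the pair $(C,\ii)$, where $\ii=t^{m-\beta}C$, and call the resulting obstruction $o_\varepsilon$.

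Put $M=\sln(\ii)$, which is killed by $t^a$. Consider the family
\[\theta_\varepsilon:\cG(\tilde B/t^b)\to\cG(C/t^b),\qquad\tilde M\to M,\quad Y\mapsto t^{m-\beta}\theta_\varepsilon(Y).\]
It is polynomial, of degree less than $D$. The map on modules given by the push-forward is $t^\beta$ times the one displayed. Therefore
\[o_\varepsilon(\phi)=\tilde o\bigl(\theta_\varepsilon^*(t^\beta\phi)\bigr)\qquad\text{for }\phi\in H^1(\cG(C/t^b),M^*).\]
Let $C_0$ be the image of $B_m$ in $C/t^b$. Then $\theta_0$ takes values in $\cG(C_0)$. By Lemma \ref{lemma tower}(2) and Proposition \ref{prop vanishing}, we have $\theta_0^*(t^\beta\phi)=0$. By Lemma \ref{lemma shrink}, for large $R$ there is $\varepsilon\neq0$ such that $o_\varepsilon$ vanishes on $H^1(\cG(C/t^b),M^*)$.

The representation $\rho=\theta_\varepsilon\tilde\rho\bmod\ii$ is full. Apply Proposition \ref{prop auxiliary} with $\ell=p$, $\jj=t^bC$, and $K$ the extension of $L$ cut out by $\rho\bmod t^a$. Then $\Gal(K'/F)=\cG(C/t^b)$. The group $\mathcal E$ contains $\SL_n(C,t^a)$, so the hypothesis on commutators holds by Lemma \ref{lemma commutators}(3). The resulting lift is full, since it agrees with $\rho$ modulo $t^2$.
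\end{proof}

In the third stage the ring is fixed.

\begin{proposition}\label{prop infinite}
For some $m_0$, there is an admissible representation $\rho_\infty$ over $B=B_{m_0}$ which is full modulo every power of $t$. At all but finitely many of its ramified places it is Steinberg, of bounded depth.
\end{proposition}

\begin{proof}
Fix $\gamma_1\in G_L$ with $\chi(\gamma_1)\neq1$. Define $a$ by $(\chi(\gamma_1)^{p^s}-1)\Lambda=t^{a-1}\Lambda$, so that $a>e$. Put $m_0=7a$. By Proposition \ref{prop middle}, there is a full admissible $\rho_{m_0}$ over $B/t^{m_0}$. Let $\ell$ be a power of $p$ divisible by $t^{6a}$. Let $K$ be the extension of $L(\mu_{2\ell})$ cut out by $\rho_{m_0}^\circ\bmod t^a$, and let $K'$ be the extension of $K$ cut out by $\psi$ and $\rho_{m_0}^\circ\bmod t^{6a}$.

The abelianization of $H(B/t^{m_0})$ is killed by $p^s$. So there is $\gamma_2\in\gamma_1^{p^s}[G_L,G_L]$ on which $\rho_{m_0}^\circ$ and $\psi$ are trivial. The field $K'$ is the compositum of a Galois extension of $F$ fixed by $\gamma_2$ and the abelian extension $F(\mu_{2\ell})$. Hence $\gamma_2$ is central in $\Gal(K'/F)$. It acts on the dual of $M=\sln(B/t^a)$ by $\chi(\gamma_1)^{p^s}$. A central element acts trivially on cohomology, so
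\[t^{a-1}H^1(K'/F,M^*)=0.\]

Suppose that $m\geq m_0$, and that $\rho_m$ is admissible over $B/t^m$ and congruent to $\rho_{m_0}$ modulo $t^{6a}$. Choose admissible local lifts to $B$. By Lemma \ref{lemma window}, the obstruction to lifting $\rho_m\bmod t^{m-a+1}$ to $B/t^{m+1}$ vanishes on $H^1(K'/F,M^*)$. Every element of $\SL_n(B/t^m,t^a)$ is the image of an element of $[G_L,G_L]$, which then lies in $G_K$. So Proposition \ref{prop auxiliary} applies with $\jj=(t^{6a})$, and gives $\rho_{m+1}\equiv\rho_m\bmod t^{m-a+1}$.

Once a place has entered the set $T$, we keep it there. We also keep its local lift to $B$, conjugating it at each step by a matrix congruent to $1$ modulo $t^{m-a+1}$. Thus the $\rho_m$ and their local lifts converge, and the limit is admissible. The depths are bounded because $K'$ and $\ell$ do not change.
\end{proof}

\section{Proof of the main results}\label{s6}

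\subsection{Finite ramification}\label{s finite}
We now work at one point of $B$ at a time. The argument is the relative deformation theory of \cite[\S6]{FKP1}; see also \cite[\S10]{Luo}. Let $E$ be one of the fields whose product is $B[1/p]$, with ring of integers $\cO$ and uniformizer $\varpi$. Let $\varrho:G_F\to\GL_n(\cO)$ be the corresponding specialization of $\rho_\infty$.

\begin{proposition}\label{prop finite}
There are finitely ramified representations $G_F\to\GL_n(\cO)$ with determinant $\delta\psi$, lying in $X_v$ at all $v\in S$, which are congruent to $\varrho$ modulo any given power of $\varpi$.
\end{proposition}

\begin{proof}
Put $\g=\sln(\cO)$ and $M_j=\g/\varpi^j$. The \emph{exponent} of an element of an $\cO$-module is the least $i$ such that $\varpi^i$ kills it. Bounds written $O(1)$ depend only on $\varrho$ and $L$. Let $\lambda:\g\to\cO$ be a surjective functional proportional to $Y\mapsto Y_{11}-Y_{22}$.

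\emph{Step 1: detecting classes.} Let $K_\infty$ be the extension of $L$ cut out by $\varrho^\circ$ and $\chi$. The closed commutator subgroup $\mathcal K$ of $\Gal(K_\infty/L)$ is an open subgroup of $\SL_n(\cO)$. By Lazard's comparison with Lie algebra cohomology \cite[V.2.4]{Laz} and Whitehead's lemma, the cohomology groups of $\mathcal K$ with values in $\g$ or its $\Z_p$-dual are finite. Hence the $G_F$-invariants of $M_j$ and $M_j^*$ have length $O(1)$, and their first cohomology over $K_\infty/F$ has exponent $O(1)$. By fullness, there is $\gamma_0\in\gamma_1^{p^s}\overline{[G_L,G_L]}$ with $\varrho^\circ(\gamma_0)=\Sigma(\gamma_0)$.

We claim that there is a constant $c$ with the following property. If $f\in H^1(G_F,M_j)$ and $\phi\in H^1(G_F,M_j^*)$ have exponent greater than $i+c$, then for some $\gamma\in G_{K_\infty}\gamma_0$, both $\lambda(f(\gamma))$ and $\phi(\gamma)|_{\cO E_{12}}$ have exponent greater than $i$. These values do not depend on the choice of cocycles.

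Restriction to $G_{K_\infty}$ lowers exponents by $O(1)$. The $\cO$-span of $f(G_{K_\infty})$ is stable under $\mathcal K$. The image of $\cO[\mathcal K]$ in $\op{End}_\cO(\g)$ is open, because $\g\otimes E$ is absolutely irreducible. So composing with $\lambda$ lowers the exponent of $f|_{G_{K_\infty}}$ by $O(1)$ again. For large $c$, the kernel of $\varpi^i\lambda\circ f$ therefore has index at least $p^2$ in $G_{K_\infty}$. The elements $\gamma$ which fail for $f$ lie in one coset of this kernel. The same holds for $\phi$, and two such cosets cannot cover $G_{K_\infty}\gamma_0$. This proves the claim.

\emph{Step 2: local families.} We attach to each admissible local representation an $E$-analytic manifold $\cY_v$ of representations through it, all with determinant $\delta\psi$. For $v\in S$ we take a neighbourhood in $X_v$, which is smooth by \eqref{setting}. In the other cases the manifold has dimension $n^2-1$, and is defined as follows.
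\begin{itemize}
\item In case (2), it consists of the unramified representations.
\item In the ramified case (3), it consists of the tame representations in which $\tau$ has the given conjugacy class.
\item In the Steinberg case, it consists of the tame representations in which $\sigma$ has distinct eigenvalues, the first two in ratio $q_v$, and $\tau-1$ maps the second eigenline to the first and kills the others.
\end{itemize}
Let $Z_v\subset Z^1(G_v,\g)$ be the lattice of integral tangent vectors at the base point. It is saturated and contains the coboundaries. Fix a large integer $j$. By the implicit function theorem, there is $m_v\geq j$ with the following property.
\begin{enumerate}
\item[$(\dagger)$] If $\varrho_v\in\cY_v$ is congruent to the base point modulo $\varpi^{m_v}$, and if $m\geq m_v$ and $z\in Z_v$, then some member of $\cY_v$ is congruent to $(1+\varpi^mz)\varrho_v$ modulo $\varpi^{m+j}$.
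\end{enumerate}
At the unramified Steinberg base point $\delta^{1/n}\otimes\Sigma|_{G_v}$, we have
\[Z_v=\{z\mid z(\tau)\in\cO E_{12},\ \lambda(z(\sigma))=0\}.\]
Let $\nu$ bound both $v_p(\chi(\gamma_0)-1)$ and the depths in Proposition \ref{prop infinite}. Up to twist, the Steinberg family depends analytically on $q_v$, which lies in a compact set of values different from $1$ when the depth is at most $\nu$. So a single $m_v=m_1$ works for all these unramified base points and their conjugates.

Let $T_1$ be a finite set containing $S$, the exceptional places of Proposition \ref{prop infinite}, and those where $\psi$ or $\varrho\bmod\varpi^{m_1}$ ramifies. For $v\in T_1$, take $\varrho|_{G_v}$ as base point. Choose $m$ so that $m-j$ exceeds $m_1$, every $m_v$ with $v\in T_1$, and the desired precision. Let $T$ consist of $T_1$ and the places where $\varrho\bmod\varpi^m$ ramifies. For $v\in T\setminus T_1$, take the unramified Steinberg base point, to which $\varrho|_{G_v}$ is congruent modulo $\varpi^{m_1}$.

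\emph{Step 3: Selmer groups.} For $i\leq j$, let $\Sel_i\subset H^1(G_{F,T},M_i)$ be the Selmer group defined by the images of the $Z_v$, and let $\Sel_i^*$ be the dual Selmer group. The image of $Z_v$ has length $i(\dim\cY_v-n^2+1)+\len H^0(G_v,M_i)$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
\begin{equation}\label{GW}
\len\Sel_i-\len\Sel_i^*=i\Delta+O(1),\qquad\Delta=\sum_{v\in S}(\dim\cY_v-n^2+1)\geq0.
\end{equation}

Put $i=\lceil j/2\rceil+c$, and suppose that $\varpi^i$ kills neither $\Sel_j$ nor $\Sel_j^*$. Apply Step 1 to classes $f$ and $\phi$ of exponent greater than $i$. Choose a place $v\notin T$ whose Frobenius $\sigma$ approximates the resulting $\gamma$. Then $\varrho|_{G_v}\equiv\delta^{1/n}\otimes\Sigma\bmod\varpi^m$, and the depth is at most $\nu$. Add $v$ to $T$, with the Steinberg family.

The classes in the new Selmer group which are unramified at $v$ lie in the kernel of $z\mapsto\lambda(z(\sigma))$ on the old one. This kernel has colength greater than $j/2$. By global reciprocity, $\langle z(\tau),\phi(\sigma)\rangle=0$ for every $z$ in the new group. So the values $z(\tau)$ form a module of length less than $j/2$. Thus $\len\Sel_j$ has decreased. After finitely many steps, $\varpi^i$ kills $\Sel_j$ or $\Sel_j^*$.

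Suppose that it kills $\Sel_j$. The map $H^1(G_{F,T},M_{j-i})\to H^1(G_{F,T},M_j)$ has kernel of length $O(1)$. So a submodule of $\Sel_j$ of colength $O(1)$ comes from $H^1(G_{F,T},M_i)$. Since the $Z_v$ are saturated and contain the coboundaries, it comes from $\Sel_i$. Hence $\len\Sel_j\leq\len\Sel_i+O(1)$. The natural map $\Sel_i^*\to\Sel_j^*[\varpi^i]$ has kernel of length $O(1)$. Now \eqref{GW} gives
\[\len\Sel_j^*\leq\len\Sel_i^*+O(1)\leq\len\Sel_j^*[\varpi^i]+O(1).\]
In either case, if $j$ was chosen large enough, we conclude that $\varpi^{j-1}\Sel_j^*=0$.

\emph{Step 4: lifting.} The representation $\varrho_m=\varrho\bmod\varpi^m$ is unramified outside $T$. At each $v\in T$ it is the reduction of some $\varrho_v\in\cY_v$ as in $(\dagger)$. Choose unramified local lifts outside $T$. By Lemma \ref{lemma window}, the obstruction to lifting $\varrho_m\bmod\varpi^{m-j+1}$ to level $\varpi^{m+1}$ vanishes on $\Sel_j^*$. On $H^1(G_{F,T},M_j^*)$ it is therefore of the form $\sum_{v\in T}\langle z_v,\cdot\rangle_v$, with $z_v\in Z_v$. By $(\dagger)$, we can move each $\varrho_v$ within $\cY_v$ so as to cancel it. Lemma \ref{lemma PT} gives $\varrho_{m+1}$, unramified outside $T$ and congruent to $\varrho_m$ modulo $\varpi^{m-j+1}$. After conjugating the $\varrho_v$ by matrices congruent to $1$ modulo $\varpi^{m-j+1}$, we can repeat this with the same $T$ and the same $\Sel_j^*$. The limit of the $\varrho_m$ has the required properties.
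\end{proof}

\begin{corollary}\label{cor char p}
There are an order $B$ over $B_0\otimes\Lambda$, an injection of $B_0$-algebras $A\to B/t$, and a finitely ramified $\rho:G_F\to\GL_n(B)$ with large image, such that $\rho\equiv r\bmod t$ and every point of $\rho|_{G_v}$ lies in $X_v$ for $v\in S$.
\end{corollary}

\begin{proof}
Take $B$ and $\rho_\infty$ from Proposition \ref{prop infinite}. The ideal $t^2B$ is open in the normalization of $B$. Apply Proposition \ref{prop finite} to each factor of the normalization, with high precision. The product of the resulting representations takes values in $\GL_n(B)$, and is congruent to $\rho_\infty$ modulo $t^2$. By Lemma \ref{lemma commutators}, its image contains $\SL_n(B,t^2)$, so it is large. The injectivity is Lemma \ref{lemma tower}(1).
\end{proof}

\subsection{The general case}
We now drop the hypotheses \eqref{setting}.

\begin{theorem}\label{main thm}
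Under Assumption \ref{ass}, there are an order $B$ over $B_0$, a surjection of $B_0$-algebras $B\to A$, and a finitely ramified lift $\rho:G_F\to\GL_n(B)$ of $r$ with large image, such that every point of $\rho|_{G_v}$ lies in $X_v$ for all $v\in S$.
\end{theorem}

\begin{proof}
Consider the points of the completed tensor product over $B_0$ of the $R_v^\delta$, $v\in S$, which lie in every $X_v$. Let $R^{\rm loc}$ be the quotient by the intersection of their kernels. Let $R$ be the profinite $B_0$-algebra classifying the lifts of $\bar r$, with no restriction on ramification, whose restrictions to the places of $S$ factor through $R^{\rm loc}$. Because of the lifts $\rho_v$, the representation $r$ defines a map $R\to A$. Let $J\subset R$ be the intersection of the kernels of all finitely ramified points with large image. We shall show that $J=0$.

Let $A'$ be a finite quotient of $R/pR$, with representation $r'$. By Lemma \ref{lemma points}, the map $R^{\rm loc}\to A'$ factors through an order all of whose points are smooth points of each $X_v$. Tensor this order over $W(k)$ with the group ring of $1+\m_{A'}$. We obtain an order $B_0'$ which maps onto $A'$. The character $\delta^{-1}\det r'$ has a tautological lift to $B_0'$, and this lift is trivial at the places of $S$. Multiplying it by $\delta$, we get a lift $\delta'$ of $\det r'$.

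Add to $S$ the places where $r'$ ramifies. At each of them in turn, Lemmas \ref{lemma finite places} and \ref{lemma points} allow us to enlarge $B_0'$ so that it carries a local lift whose points are smooth points of $\op{Spec}R_v^{\delta'}[1/p]$. We take this whole scheme as local condition; it contributes zero to \eqref{numerology}. Now \eqref{setting} holds for $r'$. Corollary \ref{cor char p} gives a map $R\to B$ which kills $J$, and whose reduction modulo $t$ is the composite $R\to A'\hookrightarrow B/t$. Hence $J$ maps to zero in $A'$.

Since $pR$ is closed, it follows that $J\subset pR$. But $R/J$ is $p$-torsion free, so $J=pJ$. Thus $J\subset\bigcap_mp^mR=0$. By Lemma \ref{lemma points}, the map $R\to A$ factors through an order all of whose points are finitely ramified and have large image. Its tensor product with the group ring of $1+\m_A$ maps onto $A$, and is the required $B$.
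\end{proof}

\begin{theorem}\label{thm all}
Let $F$ be a number field, $A$ a finite local ring, $n\geq2$, and $r:G_F\to\GL_n(A)$ a continuous representation. There are an order $B$, a surjection $B\to A$, and a finitely ramified lift $\rho:G_F\to\GL_n(B)$ of $r$ with large image.
\end{theorem}

\begin{proof}
By Lemmas \ref{lemma real} and \ref{lemma points}, there is an order $B_0\to A$ carrying lifts $\rho_v$ at all infinite places. After tensoring with a group ring as above, it also carries a lift $\delta_0$ of $\det r$ of finite order. For a real place $v$ with complex conjugation $c_v$, the element $u_v=\det\rho_v(c_v)/\delta_0(c_v)$ has square $1$ and maps to $1$ in $A$. Choose a character $\epsilon_v:G_F\to\Z/2\Z$ which is nontrivial at $v$ and at no other real place, and put $\delta=\delta_0\prod_vu_v^{\epsilon_v}$.

Let $S$ consist of the places above $p\infty$ and those where $r$ or $\delta$ ramifies. Lemmas \ref{lemma finite places} and \ref{lemma points} give lifts $\rho_v$ at the finite places of $S$, after enlarging $B_0$. Let $X_v$ be the reduced subscheme of $\op{Spec}R_v^\delta[1/p]$. The sum in \eqref{numerology} is at least $(n^2-1)([F:\Q]-\#\{v\mid\infty\})\geq0$, so Theorem \ref{main thm} applies.
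\end{proof}

Finally, let $F$ be totally real and $n=2$. Let $\cO$ be the ring of integers of a $p$-adic field with residue field $k$, and let $\delta:G_F\to\cO^\times$ be a totally odd, finitely ramified de Rham character. For each $v\mid p$, fix an inertial type and regular Hodge--Tate weights. Kisin \cite{Kis} constructs a reduced $p$-torsion free quotient $R_v^{\rm pst}$ of $R_v^\delta$ whose points are the potentially semistable lifts with these invariants. Its generic fibre has pure dimension $3+[F_v:\Q_p]$.

\begin{corollary}\label{cor geometric}
Let $A$ be a finite coefficient ring over $\cO$. Let $r:G_F\to\GL_2(A)$ have determinant $\delta$, and trace zero on every complex conjugation. Suppose that $r|_{G_v}$ factors through $R_v^{\rm pst}$ for all $v\mid p$. Then $r$ has a finitely ramified lift to an order, every point of which is absolutely irreducible, totally odd, and potentially semistable above $p$ with the given types and weights. If $F=\Q$ and $p\geq5$, every point is a twist of the representation attached to a newform.
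\end{corollary}

\begin{proof}
Let $S$ be as in the previous proof. Take the ring $R_v^{\rm pst}$ for $v\mid p$, and $R_v^\delta$ at the other finite places of $S$. At a real place, take the ring of lifts with trace $0$ and determinant $-1$. It is a completed local ring of the surface $a^2+bc=1$ over $\cO$. The completed tensor product of these rings over $\cO$ is reduced and $p$-torsion free, so Lemma \ref{lemma points} provides $B_0$ and the $\rho_v$. The sum in \eqref{numerology} is $\sum_{v\mid p}[F_v:\Q_p]-[F:\Q]=0$, and Theorem \ref{main thm} applies.

For $p\geq5$, an odd, irreducible, finitely ramified two-dimensional $p$-adic representation of $G_\Q$ which is de Rham with distinct Hodge--Tate weights is modular up to twist. This is the case of the Fontaine--Mazur conjecture completed by L.~Pan \cite{Pan}, and it gives the last assertion.
\end{proof}

\end{document}
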